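\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\LL}{\mathcal L}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bsum}[2]{\big(\textstyle\bigoplus_n #1\big)_{#2}}

\title{Closed ideals of $\mathcal L(X)$ for classical Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Banach algebra $\LL(X)$ of bounded operators on $X$ has one non-trivial closed ideal if $X$ is $\ell^p$ or $c_0$, and two if $X$ is the $c_0$-sum or the $\ell^1$-sum of the Euclidean spaces $\ell^2_n$. We prove that, up to isomorphism, this list is complete among the infinite-dimensional spaces built from separable $L^p(\mu)$- and $C(K)$-spaces by finitely many rounds of countable $\ell^p$- and $c_0$-sums: for every other such space $\LL(X)$ has exactly $2^{\cc}$ closed ideals. The main new cases are $(\bigoplus_n\ell^1_n)_{c_0}$ and its dual, $C(\omega^\omega)$ and $\ell^1\oplus c_0$. The first of these answers a problem of Laustsen, Odell, Schlumprecht and Zs\'ak in the negative.
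\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $X$ be a real or complex Banach space, and let $\LL(X)$ be the Banach algebra of bounded operators on $X$. A closed two-sided ideal of $\LL(X)$ is \textit{non-trivial} if it differs from $\{0\}$ and $\LL(X)$. We call $X$ \textit{rich} if $\LL(X)$ has at least $2^{\cc}$ closed ideals, where $\cc$ is the cardinality of the continuum. For separable $X$ this is the largest possible number, because $\LL(X)$ then has at most $\cc$ elements.

The closed ideals of $\LL(X)$ are completely known when $X$ is one of
\begin{equation}\label{list}
\ell^p\ \ (1\le p<\infty),\qquad c_0,\qquad \bsum{\ell^2_n}{c_0},\qquad \bsum{\ell^2_n}{\ell^1}.
\end{equation}
For $\ell^p$ and $c_0$ the compact operators form the only non-trivial one, by Calkin \cite{C41} and Gohberg, Markus and Feldman \cite{GMF60}. For the last two spaces there are exactly two, by Laustsen, Loy and Read \cite{LLR04} and Laustsen, Schlumprecht and Zs\'ak \cite{LSZ06}. In the opposite direction, following the work of Schlumprecht and Zs\'ak \cite{SZ18}, Johnson and Schechtman \cite{JS21} proved that $L^p(0,1)$ is rich for $1<p<\infty$, $p\ne2$. Freeman, Schlumprecht and Zs\'ak \cite{FSZ21} did the same for $\ell^p\oplus\ell^q$ and $\ell^q\oplus c_0$, where $1\le p<q<\infty$. A similar contrast is the point of departure for the study of closed subideals by Tylli and Wirzenius \cite{TW25}. Behind these results lies the question whether any further classical space has a small lattice of closed ideals.

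We answer this question for the following class. Throughout the paper $\ell^\infty$ stands for $c_0$ when it denotes an infinite-dimensional space or an infinite direct sum. Let $\mathcal C_0$ consist of the scalar field, the spaces $L^p(0,1)$ for $1\le p<\infty$, and the spaces $C(K)$ for infinite compact metric $K$. Let $\mathcal C_{d+1}$ consist of all the direct sums
\[
\big(\textstyle\bigoplus_{i\in I}X_i\big)_{\ell^p},\qquad X_i\in\mathcal C_d,\quad 1\le p\le\infty,\quad \emptyset\ne I\subset\N .
\]
A Banach space will be called \textit{classical} if it is isomorphic to a member of some $\mathcal C_d$. This covers all separable $L^p(\mu)$- and $C(K)$-spaces, their finite direct sums, the spaces $\ell^p(\ell^q)$, and all sums $(\bigoplus_n\ell^{q_n}_{k_n})_{\ell^p}$. Our main result, Theorem \ref{main}, is the following dichotomy:

\smallskip
\textit{An infinite-dimensional classical Banach space is either isomorphic to one of the spaces in \eqref{list}, or it is rich.}
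\smallskip

In Section \ref{indep} we set up a criterion for richness. It asks for operators between finite-dimensional spaces which factor through a fixed operator on every subspace of small dimension, but are far from doing so on the whole space.

Section \ref{ell1} treats the central case $X=(\bigoplus_n\ell^1_n)_{c_0}$, which was the natural candidate for an addition to \eqref{list}. Laustsen, Odell, Schlumprecht and Zs\'ak \cite{LOSZ12} asked whether the compact operators and the closure of the operators factoring through $c_0$ are the only non-trivial closed ideals of $\LL(X)$. They reduced this to a problem about random matrices, which they solved affirmatively for independent symmetric entries. Theorem \ref{c0l1} shows that $X$ and $X^*$ are in fact rich. In Section \ref{lq} we deal with arbitrary $\ell^p$-sums of finite-dimensional $\ell^q$-spaces.

In Section \ref{three} we prove that $C(\omega^\omega)$ is rich. Hence $c_0$ is the only infinite-dimensional separable $C(K)$-space that is not. We also prove that $\ell^1\oplus c_0$ is rich; here uncountably many closed ideals were found by Sirotkin and Wallis \cite{SW16}. As far as we know, the number of closed ideals had not been determined for either space. The section ends with the case of $L^1(0,1)$. The dichotomy is assembled in Section \ref{dich}.

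Some restriction on $X$ is unavoidable in a result of this kind, since the spaces of Argyros and Haydon \cite{AH11} and Tarbard \cite{Ta12} realise every positive integer as the number of non-trivial closed ideals.

Our general references are \cite{LT77}, \cite{LT79} and \cite{DJT95}. We write $\ell^p_n$ for the $n$-dimensional $\ell^p$-space, $p'$ for the conjugate exponent, $\pi_2$ for the $2$-summing norm, $K_G$ for Grothendieck's constant, and $X\approx Y$ if $X$ and $Y$ are isomorphic. An \textit{Auerbach basis} is a normalised basis of a finite-dimensional space whose coordinate functionals have norm one.

\section{Independent sequences of operators}\label{indep}

In this section we reduce richness to finite-dimensional estimates. We begin with two simple permanence properties.

\begin{remarks}\label{perm}
(1) If $X$ has a rich complemented subspace $Y$, then $X$ is rich. Indeed, a closed ideal $\mathcal I$ of $\LL(Y)$ can be recovered from the closed ideal
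\[
\{S\in\LL(X): ASB\in\mathcal I\text{ for all }B\in\LL(Y,X),\ A\in\LL(X,Y)\}.
\]

(2) The complexification of a rich real space is rich, by means of the map $\mathcal I\mapsto\mathcal I+i\mathcal I$. The complex versions of the spaces in Sections \ref{ell1}--\ref{three} are isomorphic to the complexifications of the real ones. We may therefore use real scalars until the end of Section \ref{three}.
\end{remarks}

For $T\in\LL(U,V)$ let $[T]$ be the closed linear span of the operators $ATB$, where $A\in\LL(V)$ and $B\in\LL(U)$. The next argument is the one used in \cite{JS21} and \cite{FSZ21}.

\begin{lemma}\label{ad}
Let $U$ and $V$ be isomorphic to complemented subspaces of $X$. Suppose that $c>0$ and that the operators $T_M\in\LL(U,V)$, for $M\subset\N$, satisfy
\begin{enumerate}
\item[(i)] $T_M\in[T_N]$ whenever $M\subset N$,
\item[(ii)] $\dist(T_M,[T_N])\ge c$ whenever $M\setminus N$ is infinite.
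\end{enumerate}
Then $X$ is rich.
\end{lemma}

\begin{proof}
Fix a family $\mathfrak D$ of $\cc$ infinite subsets of $\N$ with finite pairwise intersections. For $\mathfrak A\subset\mathfrak D$ let $\mathcal I_{\mathfrak A}$ be the closure of the directed union of the spaces $[T_N]$, where $N$ is a finite union of members of $\mathfrak A$. If $M\in\mathfrak D$, then (ii) shows that $T_M\in\mathcal I_{\mathfrak A}$ precisely when $M\in\mathfrak A$. The set
\[
\mathcal J_{\mathfrak A}=\{S\in\LL(X): ASB\in\mathcal I_{\mathfrak A}\text{ for all }B\in\LL(U,X),\ A\in\LL(X,V)\}
\]
is a closed ideal of $\LL(X)$. Regard $T_M$ as an operator on $X$ by composing it with a projection onto $U$ and the inclusion of $V$. It belongs to $\mathcal J_{\mathfrak A}$ if and only if $T_M\in\mathcal I_{\mathfrak A}$. Thus the ideals $\mathcal J_{\mathfrak A}$ are distinct.
\end{proof}

Let $1\le p\le\infty$, and let $T_n:E_n\to F_n$ be a bounded sequence of operators between finite-dimensional spaces. We say that $(T_n)$ is \textit{$p$-independent} if there are functionals $\varphi_n$ of norm at most $1$ on $\LL(E_n,F_n)$ and numbers $\delta_n\to0$ such that $\inf_n\varphi_n(T_n)>0$ and
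\begin{equation}\label{ind}
\big|\varphi_n\big(A\,(\textstyle\bigoplus_{m\in N}T_m)\,B\big)\big|\le\delta_n\|A\|\|B\|
\end{equation}
for all finite sets $N\subset\N\setminus\{n\}$ and all operators $B:E_n\to(\bigoplus_{m\in N}E_m)_{\ell^p}$ and $A:(\bigoplus_{m\in N}F_m)_{\ell^p}\to F_n$.

\begin{proposition}\label{indrich}
Suppose that $(T_n)$ is $p$-independent.
\begin{enumerate}
\item[(i)] The sequence $(T_n^*)$ is $p'$-independent.
\item[(ii)] If $1\le r\le p\le s\le\infty$, then every Banach space which contains complemented copies of $U=\bsum{E_n}{\ell^r}$ and $V=\bsum{F_n}{\ell^s}$ is rich.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Take adjoints in \eqref{ind}.

(ii) Let $T_M:U\to V$ act as $T_n$ on $E_n$ for $n\in M$, and as $0$ on the other summands. Condition (i) of Lemma \ref{ad} is clear. Let $J_n:E_n\to U$ and $P_n:V\to F_n$ be the natural maps. If $M\setminus N$ is infinite, put $\Phi(S)=\lim_{\mathcal U}\varphi_n(P_nSJ_n)$, where $\mathcal U$ is a free ultrafilter containing $M\setminus N$. Then $\|\Phi\|\le1$ and $\Phi(T_M)\ge\inf_n\varphi_n(T_n)$.

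Let $A\in\LL(V)$, $B\in\LL(U)$ and $n\notin N$. Since $E_n$ is finite-dimensional, $T_NBJ_n$ is the norm limit of $T_{N\cap[1,k]}BJ_n$ as $k\to\infty$. Hence \eqref{ind} and $r\le p\le s$ give $|\varphi_n(P_nAT_NBJ_n)|\le\delta_n\|A\|\|B\|$. It follows that $\Phi$ vanishes on $[T_N]$, and Lemma \ref{ad} applies.
\end{proof}

All our independent sequences come from the next result. For $G\in\LL(Y,Z)$ we denote by $G_p:\ell^p(Y)\to\ell^p(Z)$ the operator which acts as $G$ in each coordinate.

\begin{proposition}\label{crit}
Let $1\le p\le\infty$ and $C\ge1$, and let $G\in\LL(Y,Z)$ have norm one. Let $\mathcal T$ be a family of operators of norm at most $C$ between finite-dimensional spaces. Suppose that for all $D\in\N$ and $0<\eps<1$ there are $T:E\to F$ in $\mathcal T$ and a functional $\varphi$ on $\LL(E,F)$ such that $\|\varphi\|\le1$, $\varphi(T)\ge1/C$ and
\begin{enumerate}
\item[(L)] for each subspace $W\subset E$ with $\dim W\le D$ there are $B:W\to Y$ and $A:Z\to F$ with $\|A\|\|B\|\le C$ and $\|T_{|W}-AGB\|\le\eps$,
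\item[(G)] $|\varphi(AG_pB)|\le\eps\|A\|\|B\|$ for all $B:E\to\ell^p(Y)$ and $A:\ell^p(Z)\to F$.
\end{enumerate}
Then $\mathcal T$ contains a $p$-independent sequence of distinct operators.
\end{proposition}

\begin{proof}
Choose $T_n:E_n\to F_n$ and $\varphi_n$ recursively, using $D_n=1+\sum_{m<n}\dim E_m$ and $\eps_n=2^{-n}/D_n$. Let $N$, $A$ and $B=(B_m)_{m\in N}$ be as in \eqref{ind}, with $\|A\|=\|B\|=1$. Write $A(\bigoplus_{m\in N}T_m)B=S_1+S_2$, where $S_1$ collects the indices $m<n$ and $S_2$ the indices $m>n$.

The operator $S_1$ has rank less than $D_n$. By using an Auerbach basis of its range we write it as a sum of at most $D_n$ rank-one operators of norm at most $C$. Each of these has the form $A'G_pB'$ with $\|A'\|\|B'\|\le2C$. Thus $|\varphi_n(S_1)|\le2CD_n\eps_n$.

For $m>n$ we apply (L) for $T_m$ to the subspace $B_m(E_n)$, whose dimension is at most $D_m$. Normalise the resulting factorisations so that their first factors are contractions, and take their $\ell^p$-sum. This gives $\|S_2-A'G_pB'\|\le\eps_n$ for some $A'$ and $B'$ with $\|A'\|\|B'\|\le C$. Thus $|\varphi_n(S_2)|\le(C+1)\eps_n$, and \eqref{ind} holds with $\delta_n=(3C+1)2^{-n}$. Finally, \eqref{ind} forces the $T_n$ to be distinct once we discard those with $\delta_n\ge1/C$.
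\end{proof}

\section{Closed ideals associated to $(\bigoplus_n\ell^1_n)_{c_0}$}\label{ell1}

In this section we solve the problem from \cite{LOSZ12}. The same construction gives part (ii) below, which will be needed for iterated sums.

\begin{theorem}\label{c0l1}
The following spaces are rich:
\begin{enumerate}
\item[(i)] $\bsum{\ell^1_n}{c_0}$ and $\bsum{\ell^\infty_n}{\ell^1}$,
\item[(ii)] $\bsum{\ell^2_n(\ell^\infty_n)}{c_0}$ and $\bsum{\ell^2_n(\ell^1_n)}{\ell^1}$.
\end{enumerate}
\end{theorem}

The operators are averages over random rotations. They exploit a familiar fact from the theory of Euclidean sections \cite{FLM77}: a typical projection of the unit ball of $\ell^1_n$ of rank at most $\log n$ has radius $O(\sqrt{\log n/n})$.

Let $n\ge4$ be a power of $2$, and fix an orthogonal $n\times n$ matrix $w$ with entries $\pm n^{-1/2}$. Give $\Sigma=\{-1,1\}^n$ the uniform probability, with expectation $\E_\sigma$. Put $u_\sigma=\operatorname{diag}(\sigma)w$ and $\kappa=\sqrt{n/\log n}$, and define
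\begin{align*}
S&:\ell^2_n\to L^2(\Sigma;\ell^\infty_n), & (Sh)(\sigma)&=\kappa\,u_\sigma^*h,\\
R&:L^\infty(\Sigma;\ell^1_n)\to\ell^2_n, & Rx&=\kappa\,\E_\sigma\, u_\sigma x(\sigma).
\end{align*}
Below $g$ is a standard Gaussian vector in $\R^n$, and $\E$ is the expectation with respect to $g$.

\begin{lemma}\label{rot}
If $P$ is an orthogonal projection on $\ell^2_n$ of rank $D\le\log n$, then
\[
\kappa^2\,\E_\sigma\max_{j\le n}\|Pu_\sigma e_j\|^2\le9 .
\]
Moreover, $\|S\|\le3$ and $\|R\|\le3$.
\end{lemma}

\begin{proof}
From $\cosh t\le e^{t^2/2}$ we get
\[
\E_\sigma e^{\|P\sigma\|^2/4}=\E\,\E_\sigma e^{\langle\sigma,Pg\rangle/\sqrt2}\le\E\, e^{\|Pg\|^2/4}=2^{D/2}.
\]
Each vector $\sqrt n\,u_\sigma e_j$ is uniformly distributed on $\Sigma$. Hence Jensen's inequality gives
\[
n\,\E_\sigma\max_j\|Pu_\sigma e_j\|^2\le4\log(n2^{D/2})\le9\log n .
\]
The case $D=1$ says that $\|S\|\le3$, and $R$ is the restriction of $S^*$ to $L^\infty(\Sigma;\ell^1_n)$.
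\end{proof}

We next introduce the test vectors. Let $1\le m\le n$. If the coordinates of $\xi\in\R^n$ have distinct non-zero moduli, put
\[
v(\xi)=\frac1m\sum_{j\in I(\xi)}\operatorname{sgn}(\xi_j)e_j ,
\]
where $I(\xi)$ is the set of positions of the $m$ largest moduli. For almost every $g$ the formula
\[
x_g(\sigma)=v(u_\sigma^*g),\qquad\sigma\in\Sigma,
\]
defines a unit vector of $L^\infty(\Sigma;\ell^1_n)$, and $x_g$ takes only finitely many values. Let $\beta=\E\langle v(g),g\rangle$ be the expected mean of the $m$ largest of $|g_1|,\dots,|g_n|$. It is a standard fact that $\beta/\sqrt{2\log n}\to1$ as $n\to\infty$ with $m$ fixed. We always take $n$ so large, depending on $m$, that
\[
\sqrt{\log n}\le\beta\le2\sqrt{\log n}.
\]
Since each $u_\sigma^*g$ is again a standard Gaussian vector,
\begin{equation}\label{corr}
\E\langle Rx_g,g\rangle=\E\langle x_g,Sg\rangle=\kappa\beta\ge\sqrt n .
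\end{equation}

\begin{proof}[Proof of Theorem \ref{c0l1}]
In both parts we apply Proposition \ref{crit} with $p=\infty$ and with $G$ the identity of $c_0$. Thus $G_p$ is also the identity of $c_0$.

\smallskip

(i) Let $E=L^\infty(\Sigma;\ell^1_n)$ and $F=L^1(\Sigma)$. Define $J:\ell^2_n\to F$ by $(Jh)(\sigma)=\langle h,\sigma\rangle$, so that $\|h\|/\sqrt2\le\|Jh\|\le\|h\|$ by Khintchine's inequality. We put
\[
T=JR:E\to F .
\]
Given $D$ and $\eps$, choose first $m\ge(K_G/\eps)^2$ and then a large $n$ with $\log n\ge D$.

\smallskip

\textit{Verification of (L)}. Let $W\subset E$ have dimension at most $D$, and let $P$ be the orthogonal projection onto $R(W)$. Then $T_{|W}=JPR_{|W}$. By Grothendieck's theorem the operator $Pu_\sigma:\ell^1_n\to\ell^2_n$ has $2$-summing norm at most $K_G\max_j\|Pu_\sigma e_j\|$. Hence Lemma \ref{rot} yields
\[
\pi_2(PR)\le\kappa\,\E_\sigma\pi_2(Pu_\sigma)\le3K_G .
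\]
The polyhedral space $E$ embeds isometrically into $c_0$, and $2$-summing operators extend to superspaces with the same $2$-summing norm. Therefore $T_{|W}$ factors through $c_0$ with constant $3K_G$.

\smallskip

\textit{Verification of (G)}. Let $\psi_g\in F^*$ be a norm-one functional which norms $Tx_g$ and depends only on $x_g$. Put
\[
\varphi(U)=\E\,\psi_g(Ux_g),\qquad U\in\LL(E,F).
\]
Clearly $\|\varphi\|\le1$. By \eqref{corr} and the Cauchy--Schwarz inequality $\E\|Rx_g\|^2\ge1$. As $\|R\|\le3$, it follows that $\E\|Rx_g\|\ge1/3$ and $\varphi(T)\ge1/5$.

The extreme points of the unit ball of $E^*$ are the functionals $f(x)=\langle x(\sigma),\theta\rangle$, where $\sigma,\theta\in\Sigma$. The signs of the coordinates of $u_\sigma^*g$ are independent of each other and of the moduli. Hence $\E|f(x_g)|^2=1/m$ for every such $f$, and the definition of the $2$-summing norm gives
\[
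|\varphi(U)|\le\big(\E\|Ux_g\|^2\big)^{1/2}\le\pi_2(U)/\sqrt m .
\]
By Grothendieck's theorem every $A:c_0\to F$ satisfies $\pi_2(A)\le K_G\|A\|$. Consequently
\begin{equation}\label{far}
|\varphi(AB)|\le K_G\|A\|\|B\|/\sqrt m\le\eps\|A\|\|B\|
\end{equation}
for all $B:E\to c_0$ and $A:c_0\to F$.

We conclude that there is an $\infty$-independent sequence of operators of the form $\ell^\infty_{2^n}(\ell^1_n)\to\ell^1_{2^n}$. The $c_0$-sums of their domains and of their codomains are isometric to complemented subspaces of $(\bigoplus_n\ell^1_n)_{c_0}$. Now Proposition \ref{indrich} shows that this space and its dual are rich.

\smallskip

(ii) Here we take $T=S$, so that $E=\ell^2_n$ and $F=L^2(\Sigma;\ell^\infty_n)$, and we use $m=1$. Let $P$ be the orthogonal projection onto a subspace $W\subset E$ with $\dim W\le\log n$. Define $z\in F$ by $z(\sigma)_j=\kappa\|Pu_\sigma e_j\|$. Then $\|z\|\le3$ by Lemma \ref{rot}, and $|Sh|\le\|h\|z$ coordinatewise for $h\in W$. Dividing and then multiplying by $z$ factors $S_{|W}$ through a finite-dimensional $\ell^\infty$-space with constant $3$. This gives (L).

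Put $\varphi(U)=n^{-1/2}\,\E\langle x_g,Ug\rangle$. Then $\|\varphi\|\le1$, and $\varphi(S)\ge1$ by \eqref{corr}. Write $U\in\LL(E,F)$ as $(Uh)(\sigma)_j=\langle h,y_{\sigma j}\rangle$. By symmetry $\E\big(x_g(\sigma)_j\,g\big)=(\beta/n)u_\sigma e_j$, so that
\[
|\varphi(U)|\le\frac{\beta}{\sqrt n}\,\E_\sigma\max_j\|y_{\sigma j}\|\le\frac{\beta}{\sqrt n}\,\Big\|\Big(\sum_{i=1}^n|Ue_i|^2\Big)^{1/2}\Big\|_F .
\]
Krivine's theorem \cite[1.f.14]{LT79} states that every operator $A$ between Banach lattices satisfies
\begin{equation}\label{kriv}
\Big\|\Big(\sum_i|Ax_i|^2\Big)^{1/2}\Big\|\le K_G\|A\|\,\Big\|\Big(\sum_i|x_i|^2\Big)^{1/2}\Big\| .
\end{equation}
For $B:\ell^2_n\to c_0$ we have $\|(\sum_i|Be_i|^2)^{1/2}\|=\|B\|$. Thus $|\varphi(AB)|\le K_G\beta n^{-1/2}\|A\|\|B\|$, which gives (G) for large $n$. Since $F$ is isometric to $\ell^2_{2^n}(\ell^\infty_n)$, we finish as in part (i).
\end{proof}

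\begin{remark}
The operators $T=JR$ give a direct counterexample to the matrix dichotomy considered in \cite{LOSZ12}. They factor uniformly through Hilbert spaces, so the identities of the spaces $\ell^1_k$ do not factor uniformly through them. On the other hand, by \eqref{far} the distance from $T$ to the operators which factor through $c_0$ with constant $K$ is at least $1/5-K_GK/\sqrt m$.
\end{remark}

\section{Sums of finite-dimensional $\ell^q$-spaces}\label{lq}

In this section we extend Theorem \ref{c0l1} to all exponents. For $1\le p,q\le\infty$ put
\[
\delta(p,q)=\min\Big\{\Big|\frac1q-\frac12\Big|,\ \Big|\frac1q-\frac1p\Big|\Big\}.
\]

\begin{theorem}\label{sums}
Let $1\le p\le\infty$.
\begin{enumerate}
\item[(i)] If $1\le q\le\infty$ and $q\notin\{2,p\}$, then $\bsum{\ell^q_n}{\ell^p}$ is rich.
\item[(ii)] If $p\ne2$, then $\bsum{\ell^2_n(\ell^p_n)}{\ell^p}$ is rich.
\item[(iii)] If $1\le q_n\le\infty$ and $\sup_nk_n^{\delta(p,q_n)}=\infty$, then $\bsum{\ell^{q_n}_{k_n}}{\ell^p}$ is rich.
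\end{enumerate}
\end{theorem}

For parts (i) and (ii) we restrict a vector to a sparse random set of coordinates. These operators are relatives of the embeddings of Rosenthal's spaces $X_p$ \cite{R70}, which were used to separate closed ideals in \cite{SZ18}.

\begin{lemma}\label{restr}
Let $1\le a<b<\infty$, $D\in\N$ and $\eps>0$. There is $\rho>0$ with the following property. For every $N\in\N$ and every finite-dimensional space $Z$, with $V=\ell^a_N(Z)$ and $F=\ell^b_{2^N}(V)$, there are $T:V\to F$ and $Q:F\to V$ such that
\begin{enumerate}
\item[(i)] $\|T\|\le1$, $\|Q\|\le1/\rho$, $QT=I_V$, and $|\tr(QU)|\le\|U\|\dim V$ for all $U:V\to F$,
\item[(ii)] for each $W\subset V$ with $\dim W\le D$ there is $A:\ell^b_N(Z)\to F$ with $\|A\|\le2$ and $\|(T-A\iota)_{|W}\|\le\eps$, where $\iota:V\to\ell^b_N(Z)$ is the formal identity.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=b/a$ and $s=\min\{1,t-1\}$. Choose $0<\eta<1$ with $(2\eta^a)^{s}\le\eps^b$, and let $L=D(D/\eta)^a$ and $\rho=\min\{\eta^a,L^{-t}\}$. Let $\omega\subset\{1,\dots,N\}$ be a random set which contains each point independently with probability $\rho$. Denote by $P_\omega$ the corresponding coordinate projection of $V$. We identify $F$ isometrically with the $V$-valued $L^b$-space of this probability, and define
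\[
(Tx)(\omega)=\rho^{-1/b}P_\omega x,\qquad Qf=\rho^{-1/b'}\,\E\, P_\omega f(\omega).
\]

(i) Clearly $QT=I_V$ and $\|Q\|\le1/\rho$. H\"older's inequality gives $\|P_{\{i\}}Q\|\le1$ for each $i$. Hence each of the $N$ diagonal blocks of $QU$ has trace at most $\|U\|\dim Z$ in modulus. If $\|x\|\le1$ and $w_i=\|x_i\|^a$, then
\[
\|Tx\|^b=\rho^{-1}\E\Big(\sum_{i\in\omega}w_i\Big)^t=\sum_iw_i\,\E\Big[\Big(\sum_{l\in\omega}w_l\Big)^{t-1}\ \Big|\ i\in\omega\Big].
\]
Since $\sum_lw_l\le1$, this shows that $\|T\|\le1$. By Jensen's inequality it also shows that
\begin{equation}\label{flat}
\|Tx\|^b\le\big(\max_i\|x_i\|^a+\rho\big)^s .
\end{equation}

(ii) Fix an Auerbach basis of $W$. Let $I$ be the set of those $i$ for which the $i$:th coordinate of some basis vector has norm greater than $\eta/D$. Then $|I|\le L$, and $\|x_i\|\le\eta$ for $i\notin I$ whenever $x$ is in the unit ball of $W$. Thus \eqref{flat} gives $\|(T-TP_I)_{|W}\|\le\eps$. Let $A$ be the map $TP_I$ considered on $\ell^b_N(Z)$. By H\"older's inequality
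\[
\|Ax\|^b\le\sum_{i\in I}\|x_i\|^b\,\E\big[\,|\omega\cap I|^{t-1}\ \big|\ i\in\omega\big]\le(1+\rho L^t)\sum_i\|x_i\|^b ,
\]
so that $\|A\|\le2$.
\end{proof}

Condition (G) will come from the following trace estimates, whose proof is postponed to the end of the section.

\begin{lemma}\label{traces}
Below $A$ and $B$ denote arbitrary contractions.
\begin{enumerate}
\item[(i)] Let $1\le p,q\le\infty$. If $B:\ell^q_k\to\ell^p(\ell^2)$ and $A:\ell^p(\ell^2)\to\ell^q_k$, then $|\tr(AB)|\le8K_G^2\,k^{1-\delta(p,q)/2}$.
\item[(ii)] Let $2<q<\infty$ and $p\in\{1,\infty\}$, and let $G:\ell^2\to\ell^q$ be the inclusion. Then $|\tr(AG_pB)|=o(N)$, uniformly in $B:\ell^2_N\to\ell^p(\ell^2)$ and $A:\ell^p(\ell^q)\to\ell^2_N$.
\item[(iii)] Let $2<p<\infty$. Then $|\tr(AB)|=o(N^2)$, uniformly in $B:\ell^2_N(\ell^p_N)\to\ell^p$ and $A:\ell^p\to\ell^2_N(\ell^p_N)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{sums}]
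(i) and (ii). We apply Proposition \ref{crit} to the operators $T$ from Lemma \ref{restr}, with $\varphi(U)=\tr(QU)/\dim V$, in the following three situations:
\begin{enumerate}
\item[(a)] $1\le q<p<\infty$, $q\ne2$. Here $(a,b)=(q,p)$, $Z=\R$ and $G=I_{\ell^p}$.
\item[(b)] $2<q<\infty$, $p\in\{1,\infty\}$. Here $(a,b)=(2,q)$, $Z=\R$ and $G$ is the inclusion $\ell^2\to\ell^q$.
\item[(c)] $2<p<\infty$. Here $(a,b)=(2,p)$, $Z=\ell^p_N$ and $G=I_{\ell^p}$.
\end{enumerate}
In each case $\iota$ factors contractively through $G$, so that (L) holds for all $N$. Moreover $\|\varphi\|\le1=\varphi(T)$. The bound $\|Q\|\le1/\rho$ does not depend on $N$. Hence the corresponding part of Lemma \ref{traces}, applied to a multiple of $QA$, gives (G) when $N$ is large. We thus obtain a $p$-independent sequence in each case.

By Proposition \ref{indrich}, case (a) and its dual prove (i) for $1<p<\infty$. In case (b) the spaces $\ell^2_N$ and $\ell^q_{2^N}(\ell^2_N)$ embed as uniformly complemented subspaces into finite-dimensional $\ell^q$-spaces, by Khintchine's inequality. So case (b) and its dual prove (i) for $p\in\{1,\infty\}$ and $1<q<\infty$. Case (c) and its dual prove (ii) for $1<p<\infty$. The remaining cases of (i) and (ii) are Theorem \ref{c0l1}.

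\smallskip

(iii) After passing to a subsequence we may assume that $k_n^{\delta(p,q_n)}\to\infty$ and $q_n\to r\in[1,\infty]$. Since $k_n\to\infty$, our space contains a complemented copy of $(\bigoplus_n\ell^r_n)_{\ell^p}$. By (i) we may therefore assume that $r\in\{2,p\}$. We apply Proposition \ref{crit} to the identity operators of the spaces $\ell^{q_n}_{k_n}$, with $G=I_{\ell^r}$ and $\varphi=k_n^{-1}\tr$. As $\ell^p(\ell^r)$ is $1$-complemented in $\ell^p(\ell^2)$, Lemma \ref{traces}.(i) gives (G) for large $n$.

To check (L), let $x_1,\dots,x_d$ be an Auerbach basis of $W\subset\ell^{q_n}_{k_n}$, where $d\le D$, and put $u=\sum_l|x_l|$. Partition the support of $u$ into at most $m=\lceil2D^2/\eps\rceil^D$ sets, on each of which every ratio $x_l/u$ varies by at most $\eps/D^2$. The restrictions of $u$ to these sets span a subspace $W'$ isometric to $\ell^{q_n}_{m'}$, where $m'\le m$. Each $x_l$ is within $\eps/D$ of $W'$. Hence some operator $W\to W'$ is within $\eps$ of the inclusion map of $W$. For large $n$ we have $m^{|1/q_n-1/r|}\le2$, and then $W'$ is $2$-isomorphic to $\ell^r_{m'}$. This gives (L) with $C=4$, and Proposition \ref{indrich} completes the argument.
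\end{proof}

\begin{proof}[Proof of Lemma \ref{traces}]
By approximation we may assume that $B$ takes its values in finitely many coordinates. In particular, we are free to take adjoints.

\smallskip

(i) Since $\delta(p',q')=\delta(p,q)$, we may assume that $p\ge2$. For $i\le k$ and $\nu\in\N$ put $f_i(\nu)=\|(Be_i)(\nu)\|_2$ and $h_i(\nu)=\|(A^*e_i^*)(\nu)\|_2$. Then $\|f_i\|_p\le1$, $\|h_i\|_{p'}\le1$ and
\[
|\tr(AB)|\le\sum_\nu\sum_if_i(\nu)h_i(\nu).
\]
For $\omega\subset\{1,\dots,k\}$ let $F_\omega=(\sum_{i\in\omega}f_i^2)^{1/2}$ and $H_\omega=(\sum_{i\in\omega}h_i^2)^{1/2}$. We omit the subscript for the full set. By \eqref{kriv},
\begin{equation}\label{sq}
\|F_\omega\|_p\le K_G|\omega|^{1/q},\qquad\|H_\omega\|_{p'}\le K_G|\omega|^{1/q'}.
\end{equation}
As $p\ge2$, we also have $\|F\|_p\le k^{1/2}$ and $\|H\|_{p'}\le k^{1/p'}$. Hence
\[
|\tr(AB)|\le\|F\|_p\|H\|_{p'}\le K_G\min\{k^{1/2+1/q'},k^{1/q+1/p'}\},
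\]
which settles the cases $q\le2$ and $q\ge p$.

Suppose that $2<q<p$. Let $\omega$ be a random set which contains each $i$ independently with probability $\rho=k^{-1/2}$. Fix $\nu$, suppress it from the notation, and call $i$ \textit{small} if $f_i^2\le\rho F^2$ and \textit{large} otherwise. For small $i$ we have $\E[F_\omega^2\mid i\in\omega]\le2\rho F^2$. So, given $i\in\omega$, the event $F_\omega\le2\sqrt\rho\,F$ has probability at least $1/2$. It follows that
\[
\frac\rho2\sum_{i\text{ small}}f_ih_i\le\E\big(1_{\{F_\omega\le2\sqrt\rho F\}}F_\omega H_\omega\big)\le2\sqrt\rho\,F\,\E H_\omega .
\]
There are at most $1/\rho$ large indices. So, given that a large $i$ belongs to $\omega$, the probability that $\omega$ contains at most two large indices is at least $1/2$. It follows that
\[
\frac\rho2\sum_{i\text{ large}}f_ih_i\le2\,\E\big(H_\omega\max_{i\in\omega}f_i\big).
\]
Now sum over $\nu$, and use H\"older's inequality, \eqref{sq}, the bound $\|\max_{i\in\omega}f_i\|_p\le|\omega|^{1/p}$ and Jensen's inequality. The outcome is
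\begin{align*}
|\tr(AB)|&\le4K_G^2\,\rho^{-1/2}k^{1/q}(\rho k)^{1/q'}+4K_G\,\rho^{-1}(\rho k)^{1/p+1/q'}\\
&\le4K_G^2\,k\big(\rho^{1/2-1/q}+(\rho k)^{1/p-1/q}\big)\le8K_G^2\,k^{1-\delta(p,q)/2}.
\end{align*}

\smallskip

(ii) Let $A_m:\ell^q\to\ell^2_N$ and $B_m:\ell^2_N\to\ell^2$ be the components of $A$ and $B$. The vectors $a_{mj}=A_me_j$ and $b_{mj}=B_m^*e_j$ lie in the unit ball of $\ell^2_N$, and $\tr(AG_pB)=\sum_{m,j}\langle a_{mj},b_{mj}\rangle$. If $g$ is a standard Gaussian vector in $\R^N$, then Minkowski's inequality gives
\[
\alpha_m:=\Big(\sum_j\|a_{mj}\|^{q'}\Big)^{1/q'}\le2\,\E\|A_m^*g\|_{q'},\qquad
\beta_m:=\Big(\sum_j\|b_{mj}\|^2\Big)^{1/2}\le2\,\E\|B_mg\|_2 .
\]
If $p=\infty$, then $\sum_m\alpha_m\le2\E\|A^*g\|\le2\sqrt N$ and $\sum_j\|b_{mj}\|^q\le\beta_m^2\le N$. So the trace has modulus at most $2N^{1/2+1/q}$. If $p=1$, then $\sum_m\beta_m\le2\sqrt N$ and $\sum_j\|a_{mj}\|^2\le\alpha_m^{q'}\le(2\sqrt N)^{q'}$. So the trace has modulus at most $4N^{1/2+q'/4}$. Both bounds are $o(N)$.

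\smallskip

(iii) Let $V=\ell^2_N(\ell^p_N)$. The signed permutations of the basis which are isometries of $V$ form a transitive group that contains all changes of sign. Hence the average of $\gamma^{-1}AB\gamma$ over this group equals $N^{-2}\tr(AB)I_V$. This average factors contractively through $\ell^p$. If the claim failed, then the spaces $V$ would embed uniformly into $\ell^p$. By an ultrapower argument $\ell^2(\ell^p)$ would then embed into $L^p(0,1)$.

Let $f_{ij}\in L^p(0,1)$ be the image of the $j$:th basis vector of the $i$:th copy of $\ell^p$. Every operator $\ell^p\to L^2(0,1)$ is compact, so we may choose $j(i)$ with $\|f_{i,j(i)}\|_2\to0$. By the theorem of Kadec and Pe\l czy\'nski \cite{KP62}, a subsequence of $(f_{i,j(i)})$ is equivalent to the basis of $\ell^p$. This is impossible, since $(f_{i,j(i)})$ is equivalent to the basis of $\ell^2$.
\end{proof}

\section{The spaces $C(\omega^\omega)$, $\ell^1\oplus c_0$ and $L^1(0,1)$}\label{three}

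In this section we treat the three remaining building blocks. Here $C(\omega^\omega)$ denotes the space of continuous functions on the ordinal interval $[1,\omega^\omega]$.

Let $K_k=\{\sigma\subset\N:|\sigma|\le k\}$, with the topology of pointwise convergence. This countable compact space is homeomorphic to $[1,\omega^k]$. By the classification of Bessaga and Pe\l czy\'nski \cite{BP60} we have $(\bigoplus_nC(K_{k_n}))_{c_0}\approx C(\omega^\omega)$ whenever $k_n\to\infty$. Our operators average over successive blocks, a device familiar from spaces of Schreier type; compare \cite{MP21}.

\begin{theorem}\label{Cww}
The space $C(\omega^\omega)$ is rich.
\end{theorem}

\begin{proof}
Split $\tau\in K_{k^2}$ into blocks $\tau^{(1)},\dots,\tau^{(k)}$, where $\tau^{(1)}$ consists of the $k$ smallest elements of $\tau$, $\tau^{(2)}$ of the next $k$, and so on. The last blocks may be incomplete or empty. Each map $\tau\mapsto\tau^{(j)}$ is continuous, so that
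\[
(S_kf)(\tau)=\frac1k\sum_{j=1}^kf(\tau^{(j)})
\]
defines a contraction $S_k:C(K_k)\to C(K_{k^2})$. Let $k_1=2$ and $k_{n+1}=(n+1)k_n^2$, and put
\[
U=\bsum{C(K_{k_n})}{c_0},\qquad V=\bsum{C(K_{k_n^2})}{c_0}.
\]
Let $T_M:U\to V$ act as $S_{k_n}$ on the $n$:th summand for $n\in M$, and as $0$ on the others. We view elements of $U$ as functions of pairs $(m,\sigma)$, where $\sigma\in K_{k_m}$.

\smallskip

\textit{Claim}. Let $B_1,\dots,B_r\in\LL(U)$ be contractions, and let $n\ge2$ and $n\notin N$. There is a unit vector $f$ in the $n$:th summand of $U$ such that $\|S_{k_n}f\|=1$ and
\[
\|T_NB_if\|\le\frac{k_{n-1}+3}{k_n}+\frac1{n+1},\qquad i=1,\dots,r .
\]

The right-hand side tends to $0$ as $n\to\infty$. Hence the Claim yields $\|T_M-\sum_{i\le r}A_iT_NB_i\|\ge1$ for all $A_i\in\LL(V)$ whenever $M\setminus N$ is infinite. The theorem then follows from Lemma \ref{ad}.

To prove the Claim put $k=k_n$ and $\eta=1/(2k^2)$. We choose integers $t_1<\dots<t_{k^2}$ and $0=\nu_0<\nu_1<\dots<\nu_{k^2}$ recursively. If $(j-1)k<l\le jk$, let $h_l\in C(K_k)$ be the indicator function of the clopen set of those $\sigma$ which have $\{t_{(j-1)k+1},\dots,t_l\}$ as an initial segment. With the earlier choices fixed, $h_l\to0$ pointwise as $t_l\to\infty$, and hence weakly. So we can choose $t_l$ such that for all $i$
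\[
|B_ih_l(m,\sigma)|\le\eta\qquad\text{if }m\le\nu_{l-1}\text{ and }\sigma\subset[1,\nu_{l-1}].
\]
Next we use the $c_0$-condition and uniform continuity to choose $\nu_l$ such that for all $i$ we have $|B_ih_l(m,\sigma)|\le\eta$ whenever $m>\nu_l$, and
\[
|B_ih_l(m,\sigma)-B_ih_l(m,\sigma\cap[1,\nu_l])|\le\eta\qquad\text{for all }(m,\sigma).
\]
It follows that $|B_ih_l(m,\sigma)|\le2\eta$ unless $\sigma\cup\{m\}$ meets the interval $I_l=(\nu_{l-1},\nu_l]$.

Put $f=k^{-1}\sum_{l\le k^2}h_l$. Functions $h_l$ belonging to different values of $j$ have disjoint supports, so $0\le f\le1$. Moreover $S_kf(\{t_1,\dots,t_{k^2}\})=1$. By the preceding paragraph
\begin{equation}\label{count}
|B_if(m,\sigma)|\le\frac1k\Big(1+\big|\{l:(\sigma\cup\{m\})\cap I_l\ne\emptyset\}\big|\Big).
\end{equation}
For $m<n$ this is at most $(k_{n-1}+2)/k$, which gives the required bound on these summands. Let $m>n$ and $\tau\in K_{k_m^2}$. The $k_m$ blocks of $\tau$ are successive, so at most $k^2$ of them meet more than one interval $I_l$. On these blocks we use $|B_if|\le1$, and on all the others \eqref{count} gives $|B_if|\le3/k$. Thus the average over the blocks is at most $3/k+k^2/k_m\le3/k+1/(n+1)$.
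\end{proof}

For $\ell^1\oplus c_0$ we use graphs which look like trees locally. The estimate (G) below is a discrepancy bound of the kind used in communication complexity; see e.g. \cite{LS09}.

\begin{theorem}\label{l1c0}
The space $\ell^1\oplus c_0$ is rich.
\end{theorem}

\begin{proof}
By \cite{LPS88} there are arbitrarily large $\Delta$ for which there exist $\Delta$-regular graphs of arbitrarily large girth with the following property: on the orthogonal complement of the constant vectors the adjacency matrix has Hilbert space norm at most $2\sqrt\Delta$. Given $D$ and $\eps$, take such a graph with $\Delta\ge\eps^{-2}$, with girth greater than $2D^2\Delta/\eps$, and with $k\ge2\Delta$ vertices. Its adjacency matrix defines a contraction $T:\ell^1_k\to\ell^\infty_k$. We verify the conditions of Proposition \ref{crit} for $p=2$ and $G=I_{\ell^2}$.

Fix an Auerbach basis $(x_l)$ of $W\subset\ell^1_k$, where $\dim W\le D$. Let $I$ be the set of vertices at which some $|Tx_l|$ exceeds $\eps/D$. Then $|I|\le D^2\Delta/\eps$, because $\|Tx_l\|_1\le\Delta$. Also $\|(T-P_IT)_{|W}\|\le\eps$, where $P_I$ is the coordinate projection. Consider the bipartite graph on the rows and columns of $P_IT$ whose edges are the non-zero entries. A cycle in it has length at most $2|I|$, and would produce a cycle of at most this length in the original graph. So the bipartite graph is a forest. Choose a root in each component, and assign every edge to its endpoint farther from the root. This writes $P_IT$ as the sum of a $0$--$1$ matrix with at most one $1$ in each row and a $0$--$1$ matrix with at most one $1$ in each column. The first is a contraction $\ell^2_k\to\ell^\infty_k$, and the second is a contraction $\ell^1_k\to\ell^2_k$. Hence $P_IT$ factors through $\ell^2$ with constant $2$, and (L) holds.

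For $U=(U_{vw}):\ell^1_k\to\ell^\infty_k$ put
\[
\varphi(U)=\frac1{2k\Delta}\sum_{v,w}\Big(T_{vw}-\frac\Delta k\Big)U_{vw}.
\]
Then $\|\varphi\|\le1$ and $\varphi(T)=(1-\Delta/k)/2\ge1/4$. If $U$ factors contractively through a Hilbert space, then $U_{vw}=\langle a_v,b_w\rangle$ for vectors of norm at most $1$. The spectral bound now gives $|\varphi(U)|\le(2k\Delta)^{-1}\cdot2\sqrt\Delta\cdot k\le\eps$, which is (G).

Thus there is a $2$-independent sequence of operators $\ell^1_k\to\ell^\infty_k$. Apply Proposition \ref{indrich}.(ii) with $r=1$ and $s=\infty$.
\end{proof}

Johnson, Pisier and Schechtman \cite{JPS20} obtained a continuum of closed ideals of $\LL(L^1(0,1))$, and Nasseri \cite{N26} has recently studied the large ideals of this algebra. We include the next result because the dichotomy requires it, and claim no priority for it. As in \cite{JPS20}, the operators map the basis of $\ell^1$ to thin sets of characters.

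\begin{theorem}\label{L1}
The space $L^1(0,1)$ is rich.
\end{theorem}

\begin{proof}
We recursively choose groups $\Gamma_n=\{-1,1\}^{d_n}$ and sets $\Lambda_n$ of characters of $\Gamma_n$. With $D_n=1+n\sum_{m<n}|\Lambda_m|$, we require that any $D_n$ distinct members of $\Lambda_n$ are independent random signs, and that
\begin{equation}\label{size}
|\Lambda_n|\ge(nd_n+D_n)^n .
\end{equation}
This is possible for large $d_n$. Indeed, take a maximal set in which no product of between $1$ and $D_n$ distinct members is trivial. Every character is a product of at most $D_n$ of its members, so that $(|\Lambda_n|+1)^{D_n}\ge2^{d_n}$.

Let $\Gamma=\prod_n\Gamma_n$ and $\Lambda=\bigcup_n\Lambda_n$. Define $T_M:\ell^1(\Lambda)\to L^1(\Gamma)$ by $T_Me_\chi=\chi$ if $\chi\in\bigcup_{n\in M}\Lambda_n$, and $T_Me_\chi=0$ otherwise. Both spaces are isomorphic to complemented subspaces of $L^1(0,1)$. In view of Lemma \ref{ad} it suffices to derive a contradiction from
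\[
\Big\|T_M-\sum_{i=1}^rA_iT_NB_i\Big\|<\frac18,
\]
where $M\setminus N$ is infinite and $\|B_i\|\le1$. Let $n\in M\setminus N$ be large. The constants below do not depend on $n$.

Round the coordinates of a vector in the unit ball of $\ell^1$ towards zero, to multiples of $\eta$. This leaves at most $1/\eta$ non-zero coordinates, and changes the vector by at most $\sqrt\eta$ in the $\ell^2$-norm. Since $\|T_Nx\|_1\le\|x\|_2$, we can fix $\eta>0$ and an integer $s\ge r/\eta$ such that for each $\gamma\in\Lambda_n$
\begin{equation}\label{sparse}
\Big\|\gamma-\sum_{i=1}^rA_i\Big(\sum_{\chi\in F_\gamma}a_\gamma(i,\chi)\chi\Big)\Big\|_1<\frac14 .
\end{equation}
Here $F_\gamma\subset\bigcup_{m\in N}\Lambda_m$ has at most $s$ elements, and $a_\gamma(i,\chi)\in\eta\mathbb Z\cap[-1,1]$. Distinct characters are at distance $1$, so each set occurs as $F_\gamma$ for boundedly many $\gamma$.

We apply the sunflower lemma of Erd\H os and Rado \cite{ER60} and the pigeonhole principle. They give a constant $c>0$ and at least $c|\Lambda_n|^{1/s}$ characters $\gamma$ with the following properties: the sets $F_\gamma$ contain a common set $F$, the sets $F_\gamma\setminus F$ are pairwise disjoint, and the coefficients $a_\gamma(i,\chi)$ for $\chi\in F$ do not depend on $\gamma$. Discard those $\gamma$, fewer than $D_n$ in number, for which $F_\gamma\setminus F$ meets $\bigcup_{m<n}\Lambda_m$. Arrange the remaining ones, except possibly one, in pairs $(\gamma_l,\gamma_l')$, $l\le L$. By \eqref{size} we have $L/d_n\to\infty$.

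Subtracting the two instances of \eqref{sparse} gives $\|\gamma_l-\gamma_l'-\sum_iA_i\xi_{il}\|_1<1/2$. Here $\xi_{il}$ is a combination, with coefficients in $[-1,1]$, of the characters in $(F_{\gamma_l}\cup F_{\gamma_l'})\setminus F$. Altogether at most $s|\Lambda_n|\le D_{n+1}$ characters are involved, and all come from $\bigcup_{m>n}\Lambda_m$. So they are independent random signs. Integrate against $\gamma_l$ and sum over $l$. For almost every point of $\Gamma$, evaluating $A_i^*f$ at that point is a functional of norm at most $\|A_i\|$ on the finite-dimensional space of functions $f\in L^\infty(\Gamma_n)$. Hence
\[
\frac L2\le\sum_{i=1}^r\int_\Gamma\sum_{l=1}^L\xi_{il}\,A_i^*\gamma_l\le\sum_{i=1}^r\|A_i\|\int_\Gamma\max_{t\in\Gamma_n}\Big|\sum_{l=1}^L\gamma_l(t)\xi_{il}\Big|\le C\sqrt{Ld_n}.
\]
The last step is the standard bound for the maximum of $2^{d_n}$ Rademacher sums of variance at most $2sL$. This contradicts $L/d_n\to\infty$.
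\end{proof}

\section{The dichotomy for classical spaces}\label{dich}

We are now ready for the main result. The scalars may again be real or complex.

\begin{theorem}\label{main}
Let $X$ be an infinite-dimensional classical Banach space. Then exactly one of the following alternatives holds:
\begin{enumerate}
\item[(i)] $X\approx c_0$ or $X\approx\ell^p$ for some $1\le p<\infty$, and $\LL(X)$ has one non-trivial closed ideal,
\item[(ii)] $X\approx\bsum{\ell^2_n}{c_0}$ or $X\approx\bsum{\ell^2_n}{\ell^1}$, and $\LL(X)$ has two non-trivial closed ideals,
\item[(iii)] $\LL(X)$ has exactly $2^{\cc}$ closed ideals.
\end{enumerate}
\end{theorem}

Besides Theorem \ref{sums}, the proof uses the following three facts.

\smallskip

(F1) $\ell^p\oplus\ell^q$ is rich for $1\le p<q\le\infty$. This is Theorem \ref{l1c0} for $(p,q)=(1,\infty)$, and is proved in \cite{FSZ21} for all other pairs.

(F2) $L^p(0,1)$ is rich for $1\le p<\infty$, $p\ne2$, by \cite{JS21} and Theorem \ref{L1}.

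(F3) Let $K$ be an infinite compact metric space, with derived sets $K^{(h)}$. If $K^{(h)}\ne\emptyset$ for all $h\in\N$, then $C(K)$ contains a complemented copy of $C(\omega^\omega)$, and so it is rich by Theorem \ref{Cww}. If $K^{(h)}=\emptyset$, then $C(K)\approx c_0$ with a constant depending only on $h$. See \cite{BP60} and \cite{R03} for these isomorphic facts.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $1\le p\le\infty$. Let $\mathcal H_p$ be the class of finite or countable $\ell^p$-sums of non-zero finite-dimensional Hilbert spaces. For a Banach space $Y$ let $\lambda(Y)\in[1,\infty]$ be the infimum of the Banach--Mazur distances from $Y$ to the members of $\mathcal H_p$. We use Remarks \ref{perm}.(1) without further mention.

\smallskip

\textit{Claim}. If $(Y_n)_{n\in\N}$ is a sequence in $\mathcal C_d$ and $\bsum{Y_n}{\ell^p}$ is not rich, then $\sup_n\lambda(Y_n)<\infty$.

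\smallskip

For each $n$ the sum contains a complemented copy of $Y_n\oplus\ell^p$. So (F1) implies that
\begin{equation}\label{onep}
\text{no $Y_n$ contains a complemented copy of $\ell^q$ with $q\ne p$.}
\end{equation}
We argue by induction on $d$. Let $d=0$. By (F2) and \eqref{onep}, the space $L^q(0,1)$ can occur among the $Y_n$ only if $q=p=2$, and then it belongs to $\mathcal H_p$. By \eqref{onep}, the spaces $C(K)$ can occur only if $p=\infty$. In that case the $c_0$-sum of those which occur is isomorphic to $C(L)$, where $L$ is the one-point compactification of the disjoint union of the spaces $K$. By (F3) we have $L^{(h)}=\emptyset$ for some $h$, and so these $C(K)$-spaces are uniformly isomorphic to $c_0$.

Assume that the Claim holds for $d$. Let $Y_n=(\bigoplus_{i\in I_n}Y_{ni})_{\ell^{q_n}}$, where $Y_{ni}\in\mathcal C_d$, and put $\mu_n=\sup_i\lambda(Y_{ni})$. The induction hypothesis shows that $\sup_n\lambda(Y_{n,i(n)})<\infty$ for every choice of indices $i(n)\in I_n$. In particular $\mu_n<\infty$ if $I_n$ is finite. If $I_n$ is infinite, then $q_n=p$ by \eqref{onep}, and the induction hypothesis applied to $Y_n$ itself gives $\mu_n<\infty$. Choosing $i(n)$ with $\lambda(Y_{n,i(n)})\ge\mu_n/2$, we find that $\sup_n\mu_n<\infty$. We may therefore assume that all the spaces $Y_{ni}$ belong to $\mathcal H_p$.

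Now $\lambda(Y_n)=1$ if $I_n$ is infinite, and $\lambda(Y_n)\le k_n^{|1/q_n-1/p|}$ if $k_n=|I_n|$ is finite. Suppose that the Claim fails. After passing to a subsequence we have $\lambda(Y_n)\to\infty$, all $k_n$ are finite, and $k_n^{|1/q_n-1/p|}\to\infty$. Our sum contains a complemented copy of $(\bigoplus_n\ell^{q_n}_{k_n})_{\ell^p}$. By Theorem \ref{sums}.(iii) the sequence $k_n^{|1/q_n-1/2|}$ must be bounded. Thus $p\ne2$, and up to uniform isomorphisms we may assume that $q_n=2$ for all $n$.

Call $Y_{ni}$ \textit{$k$-long} if it has at least $k$ Hilbertian summands. If $k$ of the spaces $Y_{ni}$ are $k$-long, then $Y_n$ contains a $1$-complemented isometric copy of $\ell^2_k(\ell^p_k)$. By Theorem \ref{sums}.(ii) there is therefore some $k$ such that, for all large $n$, fewer than $k$ of the spaces $Y_{ni}$ are $k$-long. The $\ell^2$-sum of the remaining ones is $k$-isomorphic to a finite-dimensional Hilbert space. Hence $Y_n$ is $k$-isomorphic to an $\ell^2$-sum of at most $k$ members of $\mathcal H_p$, and so $\lambda(Y_n)\le k^2$. This contradiction proves the Claim.

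\smallskip

Finally, let $X\in\mathcal C_d$ be infinite-dimensional. If $X$ is rich, then (iii) holds because $X$ is separable. Suppose that it is not. Induction on $d$ shows that $X$ contains a complemented copy of $\ell^p$ for some $1\le p\le\infty$, so that $X\approx X\oplus\ell^p$. Apply the Claim for this $p$, with $Y_1=X$ and with $Y_n$ one-dimensional for $n\ge2$. We find that $X$ is isomorphic to an infinite $\ell^p$-sum of finite-dimensional Hilbert spaces.

If their dimensions are bounded, then $X\approx\ell^p$. Otherwise Pe\l czy\'nski's decomposition method gives $X\approx(\bigoplus_n\ell^2_n)_{\ell^p}$, and this space is isomorphic to $\ell^p$ when $1<p<\infty$; see \cite[Sections 2.a and 2.b]{LT77}. The numbers of closed ideals in (i) and (ii) are given by \cite{GMF60}, \cite{LLR04} and \cite{LSZ06}.
\end{proof}

\section{Concluding remarks}\label{conclude}

Since richness passes from complemented subspaces to the whole space, our results also apply outside the classical spaces. Here is one instance.

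\begin{corollary}
Let $Y$ be any Banach space. If $Y$ does not have finite cotype, then $\ell^1(Y)$ is rich. If $Y^*$ does not have finite cotype, then $c_0(Y)$ is rich.
\end{corollary}

\begin{proof}
By the Maurey--Pisier theorem \cite[Chapter 14]{DJT95}, a space without finite cotype contains the spaces $\ell^\infty_n$ uniformly. These copies are uniformly complemented by injectivity. If they lie in $Y^*$, then local reflexivity produces uniformly complemented copies of the spaces $\ell^1_n$ in $Y$. Now apply Theorem \ref{c0l1}.(i).
\end{proof}

The induction in Theorem \ref{main} depends on there being only finitely many rounds of direct sums. It does not cover $c_0$-sums of finite-dimensional iterated sums of unbounded depth. An example is the $c_0$-sum of the spaces of functions on finite trees, normed by the largest $\ell^2$-norm along a branch. We do not know whether this space is rich, and it is a test case for the following question.

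\smallskip

\noindent\textbf{Problem}. Let $(E_n)$ be a sequence of non-zero finite-dimensional spaces with $1$-unconditional bases, and suppose that $X=\bsum{E_n}{c_0}$ is not rich. Must $X$ be isomorphic to $c_0$ or to $\bsum{\ell^2_n}{c_0}$?

\end{document}
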